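# Szemerédi's theorem for three-term progressions, with exponent 4/19

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a subset of $\{1,\dots,N\}$ with no nontrivial three-term arithmetic progression has size at most $N\exp(-(\log N)^{4/19-o(1)})$. The best previous exponent was $1/6$. We obtain the corresponding improvement in the quantitative recurrence form of Szemerédi's theorem for $k=3$.

## 1. Introduction

Let $r_k(N)$ be the largest size of a subset of $\{1,\dots,N\}$ with no nontrivial $k$-term arithmetic progression. Szemerédi's theorem says that $r_k(N)=o(N)$. Tao [15] proved it in the following form: if $N$ is a large prime and $f:\mathbb Z_N\to[0,1]$ has mean at least $\delta$, then
$$\mathbb E_{x,r}\, f(x)f(x+r)\cdots f(x+(k-1)r)\ge c(k,\delta)>0 .$$
His bounds are effective, but of Ackermann type or worse.

**Previous results.** For general $k$, better bounds are due to Gowers [6], to Green and Tao [7] for $k=4$, and to Leng, Sah and Sawhney [11]. A recent preprint of OpenAI [12] gives $r_k(N)\ll_k N\exp(-c_k(\log N)^{\varepsilon_k})$ for some $\varepsilon_k>0$. It claims no improvement of the exponent for $k=3$.

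For $k=3$, Kelley and Meka [10] obtained the exponent $1/12$, and Bloom and Sisask [3] obtained $1/9$. The best bound known to me is Raghavan's [13]:
$$r_3(N)\le N\exp\big(-c(\log N)^{1/6}(\log\log N)^{-1/6}\big).$$
Behrend's construction [1] shows that the exponent cannot exceed $1/2$.

**New results.**

**Theorem 1.** *Let $G$ be a finite abelian group of odd order, and let $f:G\to[0,1]$ have mean at least $\delta>0$. Put $\mathcal L=\log(10/\delta)$. Then, for an absolute constant $C$,*
$$\mathbb E_{x,r\in G}\,f(x)f(x+r)f(x+2r)\ge\exp\big(-C\mathcal L^{19/4}(\log \mathcal L)^2\big).$$

**Theorem 2.** *There is an absolute constant $c>0$ such that, for all large $N$,*
$$r_3(N)\le N\exp\big(-c(\log N)^{4/19}(\log\log N)^{-8/19}\big).$$

Note that $4/19>1/5>1/6$. These results concern $k=3$ only. I do not improve the bounds for $k\ge4$.

**Method.** Suppose the density is $e^{-L}$, and ignore powers of $\log L$. Kelley–Meka sifting produces two sets of density $e^{-O(L^2)}$. Almost-periodicity then gives a constant-factor density increment on a Bohr set. In [13] each increment raises the rank by $L^2\cdot L^2$. We make two changes.

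1. We keep only one of the sifted sets, and sift it against the original set with a *bounded* exponent. The new pair has densities $e^{-O(L)}$ and $e^{-O(L^2)}$, so an increment costs rank $L^3$. This alone gives the exponent $1/5$.
2. We show that either rank $L^3$ buys an increment by a factor $e^{\ell}$, or rank $\ell^3L^2$ buys a constant-factor increment. Taking $\ell=L^{1/4}$ gives $4/19$.

**Credit.** Hölder lifting, unbalancing and sifting come from Kelley and Meka [10]; see also [2]. I use the graph viewpoint of Kelley, Lovett and Meka [9]. Weighted sifting, repeated sifting and polynomial losses in the Bohr radius appear in [13].

Section 3 combines an entropy form of Croot–Sisask sampling [4], Konyagin's idea of iterating that sampling (see [14]), and Sanders's local form of Chang's lemma. Fei [5] also works with distributions of almost-periods. Section 3 may overlap with the recent preprints [5, 8, 17], and I claim no priority for it. The paper uses only the standard facts listed in Section 2.

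## 2. Notation and standard facts

Throughout, $G$ is a finite abelian group of odd order. Fix $\varepsilon=10^{-3}$ and an integer $\sigma\ge2$ with $2(1-\varepsilon)^\sigma\le\varepsilon/10$. All implied constants are absolute.

A *measure* is a probability mass function. We write $\mu_S$ for the uniform measure on $S$, $*$ for convolution, and $\hat\mu(\gamma)=\sum_x\mu(x)\gamma(x)$. The norms $\|\cdot\|_1$ and $\|\cdot\|_2$ use counting measure. For $h:G\to\mathbb R$ and nonempty $S$, put
$$h_S(x)=\mathbb E_{y\in S}\,h(x+y),\qquad \|h\|_{r,S}=\big(\mathbb E_{x\in S}|h(x)|^r\big)^{1/r}.$$
If $\nu$ is supported on a symmetric set $T$, then $\mu_{S+T}*\nu$ equals $1/|S+T|$ on $S$. Hence
$$\mu_S\le \frac{|S+T|}{|S|}\,\mu_{S+T}*\nu. \tag{1}$$

**Bohr sets.** Let $\Gamma$ be a set of $d\ge1$ characters. The Bohr set of rank $d$ and radius $\rho$ is
$$B=\{x:|\arg\gamma(x)|<2\pi\rho\text{ for all }\gamma\in\Gamma\}.$$
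Its dilate $B_\lambda$ has the same characters and radius $\lambda\rho$. It is *regular* if
$$\big||B_{1+\lambda}|-|B|\big|\le100d|\lambda||B|\quad\text{whenever }|\lambda|\le1/(100d).$$
For $\rho\le1$ we have $|B|\ge\rho^d|G|$, and $B_\lambda$ is regular for some $\lambda\in[1/2,1]$; see [16, §4.4].

For regular $B$, let $B^\circ$ be a regular dilate by a factor in $[1/(400d),1/(200d)]$. Then
$$|B+B^\circ+B^\circ|\le2|B|.$$

For $D\ge2$, a *refinement of $B$ of cost $D$* is a regular Bohr set $V\subseteq B$ with
$$\operatorname{rank}V\le d+O(D\log D),\qquad \operatorname{radius}V\ge\rho\,(dD)^{-O(1)}.$$
Passing to $B^\circ$ is a refinement of any cost. A bounded number of successive refinements of cost $O(D)$ is a refinement of cost $D$.

**Entropy.** We write $H$, $I$ and $\mathrm{KL}$ for entropy, mutual information and relative entropy, with natural logarithms. Besides the chain rule, concavity and data processing, we use
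$$\|\mu-\nu\|_1^2\le2\,\mathrm{KL}(\mu\|\nu),\qquad \|\sqrt\mu-\sqrt\nu\|_2^2\le \mathrm{KL}(\mu\|\nu), \tag{2}$$
$$\mathbb E_\mu\log F\le \mathrm{KL}(\mu\|\nu)+\log\mathbb E_\nu F\qquad(F>0). \tag{3}$$
We also use the Kaimanovich–Vershik inequality: the differences $H(\mu*\tau^{*(j+1)})-H(\mu*\tau^{*j})$ are nonnegative and nonincreasing in $j\ge0$.

## 3. Almost-periodicity

Call a measure $\mu$ *$a$-thick for $B$* if
$$H(\mu)\ge\log|\operatorname{supp}\mu+B|-a.$$
In that case $H(\mu*\theta)\le H(\mu)+a$ for every measure $\theta$ supported on $B$.

**Theorem 3.** *Let $B$ be a Bohr set and $a,b\ge2$. Let $\mu$ be $a$-thick for $B$, and let $(\nu_i)$ be a finite nonempty family of measures, each $b$-thick for $B$. Then $B$ has a refinement $V$ of cost $ab$ such that*
$$\mathbb E_i\|\mu*\nu_i*\mu_V-\mu*\nu_i\|_1\le\varepsilon .$$

We need two lemmas. Fix a set $C\subseteq G$. Say that a measure $\tau$ has *defect at most $D$* if it is a finite mixture $\tau=\mathbb E_\omega\tau_\omega$, where each $\tau_\omega$ is supported on a translate of $C$ and
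$$\mathbb E_\omega H(\tau_\omega)\ge\log|C|-D.$$

**Lemma 4 (sampling).** *Let $\tau$ be symmetric with defect at most $D$. Suppose that measures $\mu$ and $(\nu_i)$ satisfy*
$$H(\mu*\tau)-H(\mu)\le s,\qquad \mathbb E_i\big[H(\nu_i*\tau)-H(\nu_i)\big]\le s'.$$
*For every integer $q\ge1$ there is a symmetric measure $\tau'$, supported on $\operatorname{supp}\tau-\operatorname{supp}\tau$ and of defect at most $D+qs$, such that*
$$\mathbb E_i\|\mu*\nu_i*\tau'-\mu*\nu_i\|_1\le\sqrt{2s'/q}.$$

*Proof.* Sample $\omega$, and then $X\sim\tau_\omega$. Independently sample $U=(U_1,\dots,U_q)\sim\mu^{\otimes q}$, and put $O=(X+U_1,\dots,X+U_q)$. Given $O$, sample $X'$ from the law of $X$ given $O$, conditionally independently of $(\omega,X,U)$.

Let $\tau'$ be the law of $T=X-X'$. It is symmetric and has the stated support. Since $(X',O)$ has the same law as $(X,O)$, we have $X'\sim\tau$ and $U_j+T=O_j-X'\sim\mu$.

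Given $(\omega,O,X')$, the variable $T$ lies in a translate of $C$. Moreover
$$H(T\mid\omega,O,X')=H(X\mid\omega,O)=H(X\mid\omega)-I(X;O\mid\omega),$$
and
$$I(X;O\mid\omega)=H(O\mid\omega)-qH(\mu)\le\sum_jH(O_j)-qH(\mu)\le qs.$$
This proves the bound on the defect.

Fix $i$. Take $W\sim\nu_i$ independent of everything above, and put $Z=W+T$. Since $Z$ is a function of $(X,W-X')$ and $U$ is independent of $X$,
$$I(U;Z)\le I(U;W-X'\mid X)\le H(W-X')-H(W)=:s_i'.$$
As $\tau$ is symmetric, $\mathbb E_is_i'\le s'$.

The $U_j$ are independent, so $\sum_jI(U_j;Z)\le I(U;Z)$. Thus $I(U_j;Z)\le s_i'/q$ for some $j$. By (2), the law of $(U_j,Z)$ is within $\sqrt{2s_i'/q}$ in $\ell^1$ of the product of its marginals.

Now add the two coordinates. The joint law becomes the law of $(U_j+T)+W$, which is $\mu*\nu_i$. The product law becomes $\mu*\nu_i*\tau'$. Averaging over $i$ and using concavity of the square root completes the proof. ∎

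**Lemma 5 (local Chang lemma).** *Fix an absolute constant $\eta\in(0,1)$. Let $C$ be a regular Bohr set, and let $\pi$ be supported on $C$ with $H(\pi)\ge\log|C|-D$, where $D\ge2$. If $C$ has rank $d$ and radius $\rho\le1$, there is a regular Bohr set $V\subseteq C$, of rank at most $d+O(D)$ and radius at least $\rho(dD)^{-O(1)}$, such that*
$$|\gamma(t)-1|\le\eta\quad\text{whenever }t\in V\text{ and }|\hat\pi(\gamma)|\ge1/2.$$

*Proof.* Put $n=\lceil16(D+2)\rceil$. Let $C'$ be a regular dilate of $C$ by a factor in $[1/(200dn),1/(100dn)]$, and put
$$\beta=\mu_{C_{1+1/(100d)}}*\mu_{C'}^{*n}.$$
Then $\beta\ge\mu_C/2$, so $\mathrm{KL}(\pi\|\beta)\le D+\log2$.

Let $\Delta=\{\gamma:|\hat\pi(\gamma)|\ge1/2\}$ and $\Lambda=\{\gamma:|\hat\mu_{C'}(\gamma)|\ge1/2\}$. Call a sequence $(\gamma_j)$ in $\Delta$ *independent* if no product $\prod\gamma_j^{e_j}$, with $e_j\in\{-1,0,1\}$ not all zero, lies in $\Lambda$.

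Suppose there is an independent sequence of length $n$. Choose $|c_j|=1$ with $c_j\hat\pi(\gamma_j)\ge1/2$, and put
$$F=\prod_{j=1}^n\big(1+\tfrac14\operatorname{Re}(c_j\gamma_j)\big).$$
Expanding the product gives $\mathbb E_\beta F\le1+(5/4)^n2^{-n}\le2$. Since $\log(1+x)\ge x-x^2$ for $|x|\le1/4$, we also have $\mathbb E_\pi\log F\ge n/16\ge D+2$. This contradicts (3).

So a maximal independent sequence $(\gamma_j)$ has fewer than $n$ terms. By maximality, each $\gamma\in\Delta$ has the form $\chi\prod\gamma_j^{e_j}$ with $\chi\in\Lambda$ and $e_j\in\{-1,0,1\}$.

Put $\lambda=\eta/(800dn)$. For $t\in C'_\lambda$ and $\chi\in\Lambda$, regularity gives
$$\tfrac12|\chi(t)-1|\le\|\mu_{C'+t}-\mu_{C'}\|_1\le200d\lambda .$$
Adjoin the $\gamma_j$ to the characters of $C'_\lambda$, and let $V$ be a regular dilate of the result by a factor in $[1/2,1]$. For $t\in V$ and $\gamma\in\Delta$ we get $|\gamma(t)-1|\le400d\lambda+7n\lambda\le\eta$. ∎

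*Proof of Theorem 3.* Put $\kappa=(\varepsilon/18)^2$ and $J=\lceil\log_2(a/\kappa)\rceil$. Let $C$ be a regular dilate of $B$ by a factor in $[\frac12\, 4^{-J-1},4^{-J-1}]$. Defects are measured with respect to $C$.

**Step 1: iteration.** Start with $\tau_0=\mu_C$, which has defect $0$. We construct symmetric measures $\tau_1,\dots,\tau_J$, with $\tau_n$ supported on $C_{2^n}$. Write
$$\theta_n=\tau_1^{*2}*\tau_2^{*4}*\cdots*\tau_n^{*2^n},\qquad \mu_n=\mu*\theta_n,\qquad \nu_{i,n}=\nu_i*\theta_n,$$
where $\theta_0$ is the point mass at $0$. Each $\theta_n$ is supported on $C_{4^{n+1}}\subseteq B$.

Put $a_0=a$ and $b_0=b$. For $n\ge1$ put
$$a_n=H(\mu_n)-H(\mu_{n-1}),\qquad b_n=\mathbb E_i\big[H(\nu_{i,n})-H(\nu_{i,n-1})\big].$$
These are nonnegative, and thickness gives $\sum_{n\ge1}a_n\le a$ and $\sum_{n\ge1}b_n\le b$. We have
$$H(\mu_n*\tau_n)-H(\mu_n)\le\frac{a_n}{2^n},\qquad \mathbb E_i\big[H(\nu_{i,n}*\tau_n)-H(\nu_{i,n})\big]\le\frac{b_n}{2^n}. \tag{4}$$
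This follows from thickness for $n=0$, and from the Kaimanovich–Vershik inequality for $n\ge1$.

Given $\tau_0,\dots,\tau_n$ with $n<J$, define
$$\varepsilon_n=\frac{\varepsilon}{20}\Big(\frac{a_n}a+\frac{b_n}b+\frac1J\Big),\qquad q_n=\lfloor2^{n+5}b_n/\varepsilon_n^2\rfloor+1.$$
Obtain $\tau_{n+1}$ by applying Lemma 4 to $\tau_n$, $\mu_n$ and $(\nu_{i,n})$ with $q=q_n$. Since $\varepsilon_n^2\ge\varepsilon^2a_nb_n/(100ab)$, the defect grows by at most
$$q_na_n/2^n\le32a_nb_n/\varepsilon_n^2+a_n=O(ab).$$
Passing from $\mu_n*\nu_{i,n}$ to $\mu_{n+1}*\nu_{i,n+1}$ convolves with $2^{n+2}$ copies of $\tau_{n+1}$. By the triangle inequality,
$$\mathbb E_i\|\mu_{n+1}*\nu_{i,n+1}-\mu_n*\nu_{i,n}\|_1\le2^{n+2}\sqrt{\frac{2b_n}{2^nq_n}}\le\varepsilon_n.$$
As $\sum_{n<J}\varepsilon_n\le\varepsilon/4$, we conclude that
$$\mathbb E_i\|\mu_J*\nu_{i,J}-\mu*\nu_i\|_1\le\varepsilon/4. \tag{5}$$
Also $\tau_J$ has defect at most $D=O(ab\log a)$, and (4) gives $H(\mu_J*\tau_J)-H(\mu_J)\le\kappa$.

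**Step 2: passing to a Bohr set.** Write $\tau_J=\mathbb E_\omega\tau_\omega$ as in the definition of defect. The quantities $H(\mu_J*\tau_\omega)-H(\mu_J)$ and $\log|C|-H(\tau_\omega)$ are nonnegative. Their means are at most $\kappa$ (by concavity) and $D$. By Markov's inequality and a translation, there is a measure $\pi$ on $C$ with
$$H(\mu_J*\pi)-H(\mu_J)\le3\kappa,\qquad H(\pi)\ge\log|C|-3D.$$
Let $V$ be given by Lemma 5 with $\eta=\sqrt\kappa$. It is a refinement of $B$ of cost $ab$.

Put $\phi=\sqrt{\mu_J}$ and $w(\gamma)=|\hat\phi(\gamma)|^2/|G|$, so that $\sum_\gamma w(\gamma)=1$. Parseval's identity, the fact that the mean minimises mean square distance, and (2) give
$$\begin{aligned}
\sum_\gamma w(\gamma)\big(1-|\hat\pi(\gamma)|^2\big)&=\mathbb E_{t\sim\pi}\|\phi(\cdot-t)-\phi*\pi\|_2^2\\
&\le\mathbb E_{t\sim\pi}\|\phi(\cdot-t)-\sqrt{\mu_J*\pi}\|_2^2\\
&\le\mathbb E_{t\sim\pi}\mathrm{KL}\big(\mu_J(\cdot-t)\,\|\,\mu_J*\pi\big)\\
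&=H(\mu_J*\pi)-H(\mu_J)\le3\kappa.
\end{aligned}$$
So the characters with $|\hat\pi(\gamma)|<1/2$ have total $w$-weight at most $4\kappa$. For $t\in V$ it follows that
$$\|\phi(\cdot-t)-\phi\|_2^2=\sum_\gamma w(\gamma)|\gamma(t)-1|^2\le17\kappa.$$
By Cauchy–Schwarz, $\|\mu_J(\cdot-t)-\mu_J\|_1\le2\sqrt{17\kappa}\le\varepsilon/2$. Hence $\|\mu_J*\mu_V-\mu_J\|_1\le\varepsilon/2$. Combining this with two uses of (5) proves the theorem. ∎

## 4. Sifting twice

**Lemma 6 (first sifting).** *Let $g=\alpha^{-1}1_A$, where $A\subseteq G$ and $0<\alpha\le1$. Let $\Omega,Y\subseteq G$ be nonempty, let $p,s\ge1$ be integers, and let $K\ge1$. Suppose*
$$\mathbb E_{y_1,\dots,y_s\in Y}\Big(\mathbb E_{w\in\Omega}\prod_{i=1}^sg(w+y_i)\Big)^p\ge K^p.$$
*Then some $Y'\subseteq Y$ satisfies $|Y'|\ge\varepsilon\alpha^{p+1}|Y|$ and $\|g_{Y'}\|_{s,\Omega}^s\ge K-\varepsilon$.*

*Proof.* Call the left side $Z_p$. Then $Z_p\ge1$ and $Z_{p+1}\ge Z_p^{1+1/p}\ge KZ_p$.

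For $\mathbf w\in\Omega^p$ put $Y(\mathbf w)=Y\cap\bigcap_j(A-w_j)$ and $\beta(\mathbf w)=\alpha^{-p}|Y(\mathbf w)|/|Y|$. Expanding the powers gives
$$Z_p=\mathbb E_{\mathbf w}\beta(\mathbf w)^s,\qquad Z_{p+1}=\mathbb E_{\mathbf w}\beta(\mathbf w)^s\|g_{Y(\mathbf w)}\|_{s,\Omega}^s,$$
where empty sets contribute zero. Since $g\le1/\alpha$, the tuples with $\beta(\mathbf w)<\varepsilon\alpha$ contribute at most $\varepsilon\le\varepsilon Z_p$ to $Z_{p+1}$. One of the remaining tuples therefore gives the required set. ∎

Let $2\le a\le b$ and $K\ge1$, and let $r\ge\sigma$ be an integer. Call $(h,B,\Omega,Y)$ an *$(a,b,r,K)$-configuration* if $h:G\to[0,e^a]$, $B$ is a regular Bohr set, and the nonempty sets $\Omega,Y$ satisfy
$$|\Omega+B+B|\le2|\Omega|,\qquad |Y+B|\le e^b|Y|,\qquad \|h_Y\|_{r,\Omega}\ge K.$$

Given a configuration, let $P_0$ be the law of $u=(y_1+x',\dots,y_r+x')$, where $x'\in B$ and $y_1,\dots,y_r\in Y$ are independent and uniform. Put
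$$X_u=B\cap\bigcap_{j=1}^r(u_j-Y),\qquad h^u(x)=\prod_{j=1}^rh(x+u_j),\qquad F(u)=\mathbb E_{x\in\Omega+B}\,h^u(x).$$
When $F(u)>0$, define the measure $\xi_u=h^u\mu_{\Omega+B}/F(u)$. Note that **$P_0$ and $X_u$ do not depend on $h$**.

Call $u$ *good for $h$* if:

- (G1) $F(u)\ge1/20$, so that $\xi_u\le20h^u\mu_{\Omega+B}\le20e^{ra}\mu_{\Omega+B}$;
- (G2) $|X_u|\ge e^{-r(a+b)}|B|/20$;
- (G3) $\xi_u*\mu_{X_u}$ gives mass at least $1-\varepsilon$ to $S=\{z:h_Y(z)\ge(1-\varepsilon)K\}$.

The bound in (G1) does not involve $b$. This is the source of the first saving.

**Lemma 7 (second sifting).** *For every configuration, $P_0(u\text{ is good})\ge e^{-ra}/4$.*

*Proof.* By (1),
$$Z:=\mathbb E_{u\sim P_0}F(u)=\mathbb E_{x\in\Omega+B,\,x'\in B}\,h_Y(x+x')^r\ge K^r/2\ge1/2.$$
Define the measure $P=FP_0/Z$. Then $P\le2e^{ra}P_0$. We show that each condition fails with $P$-probability at most $1/10$.

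For (G1), the probability of failure is at most $1/(20Z)\le1/10$.

For (G2), note that $P_0(u)=|X_u|/(|B||Y|^r)$ and that $P_0$ is supported on $(Y+B)^r$. So (G2) fails with $P_0$-probability at most $e^{-ra}/20$, and hence with $P$-probability at most $1/10$.

For (G3), sample $u\sim P$, and then independently $x\sim\xi_u$ and $x'\sim\mu_{X_u}$. Summing over $u$ shows that $(x,x')$ has law
$$Z^{-1}\mu_{\Omega+B}(x)\,\mu_B(x')\,h_Y(x+x')^r.$$
Thus $x+x'\notin S$ with probability at most $(1-\varepsilon)^rK^r/Z\le2(1-\varepsilon)^r\le\varepsilon/10$. Markov's inequality gives the claim.

Hence $P(\text{good})\ge1/2$, and the lemma follows from $P\le2e^{ra}P_0$. ∎

**Proposition 8.**

*(a) Let $(h_i,B,\Omega,Y)$ be a finite nonempty family of $(a,b,r,K)$-configurations, differing only in $h_i$. Suppose $u$ is good for every $h_i$, with associated measures $\xi_{i,u}$. Then $B$ has a refinement $V$ of cost $r^2ab$ such that*
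$$\mathbb E_i\,\mathbb E_{x\sim\xi_{i,u}}\,\mathbb E_{x'\in X_u,\,y\in Y}\,(h_i)_V(x+x'+y)\ge(1-3\varepsilon)K.$$

*(b) For every $(a,b,r,K)$-configuration $(h,B,\Omega,Y)$, there is a refinement $V$ of $B$ of cost $r^2ab$ with $\max h_V\ge(1-3\varepsilon)K$.*

*Proof.* By (G2) and $|X_u+B^\circ|\le2|B|$, the measure $\mu_{X_u}$ is $O(rb)$-thick for $B^\circ$. By (G1) and $|\Omega+B+B^\circ|\le2|\Omega|$, each $\xi_{i,u}$ is $O(ra)$-thick for $B^\circ$.

Apply Theorem 3 to obtain $V$. By (G3), the measure $\xi_{i,u}*\mu_{X_u}*\mu_V$ gives the set $\{(h_i)_Y\ge(1-\varepsilon)K\}$ mass at least $1-2\varepsilon$, on average over $i$. Since $h_i\ge0$, part (a) follows. Part (b) follows from (a) and Lemma 7. ∎

## 5. A large increment or a cheap one

From now on, $L$ is an integer exceeding a suitable absolute constant, and $\ell=L^{1/4}$.

**Proposition 9.** *Let $g=\alpha^{-1}1_A$ with $e^{-L}\le\alpha\le1$. Let $B$ be a regular Bohr set. Suppose $Y\subseteq B$ and $\Omega\subseteq G$ satisfy*
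$$|Y|\ge e^{-90L^2}|B|,\qquad |\Omega+B+B+B+B|\le2|\Omega|,\qquad \|g_Y\|_{2,\Omega}\ge1.1 .$$
*Then $B$ has a refinement $V$ such that either*

- *(i) $V$ has cost $L^3$ and $\max g_V\ge e^\ell$; or*
- *(ii) $V$ has cost $\ell^3L^2$ and $\max g_V\ge1.05$.*

*Proof.* Put $B'=B^\circ$ and $\Omega'=\Omega+B'+B$. Then $\Omega\subseteq\Omega'$ and
$$|Y+B'|\le e^{100L^2}|Y|,\qquad |\Omega'+B'+B'|\le2|\Omega|. \tag{6}$$
So $(g,B',\Omega,Y)$ is an $(L,100L^2,\sigma,1.1)$-configuration. Let $P_0$, $X_u$, $g^u$ and $\xi_u$ be its associated objects. Define
$$\mathcal N(u)=\|(g^u)_{-Y}\|_{2,\Omega'},\qquad M=e^{2\sigma\ell}.$$

**Case 1: some good $u$ has $\mathcal N(u)\le M$.**

Proposition 8(a), applied to the single function $g$, gives a refinement $V$ of $B'$ of cost $L^3$ such that
$$\mathbb E_{w\sim\xi_u*\mu_Y}\,\mathbb E_{x'\in X_u}\,g_V(w+x')\ge1.09. \tag{7}$$
If $\max g_V\ge e^\ell$, then (i) holds. So assume that $h:=g_V$ is bounded by $e^\ell$.

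The measure $\xi_u*\mu_Y$ is supported on $\Omega'$. Write it as $\psi\mu_{\Omega'}$, so that $\|\psi\|_{1,\Omega'}=1$. By (G1) and (6), $\psi\le40(g^u)_{-Y}$ on $\Omega'$. Hence $\|\psi\|_{2,\Omega'}\le40M$.

For $r\ge2$, Hölder's inequality and interpolation between these two norms turn (7) into
$$1.09\le\|h_{X_u}\|_{r,\Omega'}\,\|\psi\|_{r/(r-1),\Omega'}\le\|h_{X_u}\|_{r,\Omega'}\,(40M)^{2/r}.$$
So $\|h_{X_u}\|_{r,\Omega'}\ge1.08$ for some integer $r$ with $\sigma\le r=O(\ell)$.

By (G2), $|X_u+(B')^\circ|\le2|B'|\le e^{O(L^2)}|X_u|$. Thus $(h,(B')^\circ,\Omega',X_u)$ is an $(\ell,O(L^2),r,1.08)$-configuration. Proposition 8(b) gives a refinement $V'$ of $(B')^\circ$ of cost $\ell^3L^2$ with $\max h_{V'}\ge1.05$.

Finally, $h_{V'}=(g_{V'})_V$ is an average of translates of $g_{V'}$. Hence $\max g_{V'}\ge1.05$, and (ii) holds with $V'$. The set $V$ was used only to define $h$, so its rank does not enter the cost.

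**Case 2: every good $u$ has $\mathcal N(u)>M$.**

The measure $P_0$ is an average of the uniform measures on the sets $(Y+x')^\sigma$. By Lemma 7, some translate $Y_1$ of $Y$ has the property that
$$E=\{u\in Y_1^\sigma:\mathcal N(u)>M\}$$
has size at least $\frac14e^{-\sigma L}|Y_1|^\sigma$.

For each $u\in E$, the tuple $(g^u,B',\Omega',-Y)$ is a $(\sigma L,100L^2,\sigma,M)$-configuration, by (6) and $\sigma\ge2$. These configurations share the same base measure on tuples $t\in G^\sigma$, and the same sets
$$X'_t=B'\cap\bigcap_j(t_j+Y).$$
By Lemma 7 and averaging, a single $t$ is good for $g^u$ for all $u$ in a set $E'\subseteq E$ with $|E'|\ge\frac14e^{-\sigma^2L}|E|$. Fix this $t$. For $u\in E'$ let $\zeta_u$ be the associated measure in (G1), so that
$$\zeta_u\le20e^{\sigma^2L}\mu_{\Omega'+B'}.$$

Apply Proposition 8(a) to the family $(g^u)_{u\in E'}$. We obtain one refinement $V$ of $B'$, of cost $L^3$, such that
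$$\mathbb E_{u\in E'}\,\mathbb E_{x\sim\zeta_u}\,\mathbb E_{x'\in X'_t,\,y\in Y}\,(g^u)_V(x+x'-y)\ge M/2.$$
Fix a value $z$ of $x'-y$ for which the average over $(u,x)$ is at least $M/2$.

The joint law of $(u,x)$ is at most $e^{C_1L}$ times the uniform measure on $Y_1^\sigma\times(\Omega'+B')$, for an absolute constant $C_1$. By Jensen's inequality,
$$\mathbb E_{x\in\Omega'+B'}\,\mathbb E_{u\in Y_1^\sigma}\,(g^u)_V(x+z)^L\ge K^L,\qquad\text{where }K=\tfrac12e^{-C_1}M.$$
So for some translate $\Omega''$ of $V$,
$$\mathbb E_{u\in Y_1^\sigma}\Big(\mathbb E_{w\in\Omega''}\prod_{j=1}^\sigma g(w+u_j)\Big)^L\ge K^L.$$
Since $L$ is large, $K-\varepsilon\ge(2e^\ell)^\sigma$. Lemma 6, with $s=\sigma$ and $p=L$, gives $Y_2\subseteq Y_1$ with
$$|Y_2|\ge e^{-O(L^2)}|Y_1|,\qquad \|g_{Y_2}\|_{\sigma,\Omega''}\ge2e^\ell.$$

We have $|\Omega''+V^\circ+V^\circ|\le2|\Omega''|$ and $|Y_2+V^\circ|\le|Y_1+B'|\le e^{O(L^2)}|Y_2|$. Thus $(g,V^\circ,\Omega'',Y_2)$ is an $(L,O(L^2),\sigma,2e^\ell)$-configuration. Proposition 8(b) gives a further refinement $V'$ of cost $L^3$ with $\max g_{V'}\ge e^\ell$. So (i) holds. ∎

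## 6. The density increment

Fix $A\subseteq G$. For a Bohr set $B$, put $\alpha(B)=\max_x|A\cap(x+B)|/|B|$.

**Proposition 10.** *Let $B$ be a regular Bohr set of rank $d$ and radius $\rho\le1$, with $\alpha(B)\ge e^{-L}$. There is a regular Bohr set $V$, of radius at least $\rho(dL)^{-O(1)}$, for which one of the following holds.*

- *(a) $V$ has rank $d$, and $A$ contains at least $e^{-3L}|V|^2/8$ triples $(x,y,z)$ with $x+z=2y$.*
- *(b) $V$ has rank at most $d+O(L^{11/4}\log L)$, and $\alpha(V)\ge(1+10^{-4})\alpha(B)$.*
- *(c) $V$ has rank at most $d+O(L^3\log L)$, and $\alpha(V)\ge e^{\ell}\alpha(B)$.*

*Proof.* Put $\alpha=\alpha(B)$, $g=\alpha^{-1}1_A$, $\eta=10^{-4}$ and $\lambda=\eta/(500d)$. Let $R$ be a regular dilate of $B$ by a factor in $[\lambda/2,\lambda]$. Let $Q$ be a regular dilate of $R$ by a factor in $[\lambda/4,\lambda/2]$. Put $\Omega=R_{1+\lambda}$. Then
$$Q+Q\subseteq R_\lambda,\qquad |B+R|\le(1+\eta)|B|,\qquad |R_{1+5\lambda}|\le(1+\eta)|R|. \tag{8}$$

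**Choosing a centre.** If $\max g_Q\ge1+\eta$, then (b) holds with $V=Q$. Assume otherwise. By (1) with $\nu=\mu_Q$, and by (8), the functions $g_R$ and $g_\Omega$ are at most $(1+\eta)^2\le1+3\eta$ everywhere. So is $(g_Q)_Q$.

Now use $\max g_B=1$, and apply (1) with $S=B$, $T=R$ and $\nu=\frac12(\mu_R+\mu_Q*\mu_Q)$. This gives a point at which $\frac12\big(g_R+(g_Q)_Q\big)\ge1-\eta$. Translate $A$ so that this point is $0$. Then
$$g_R(0)\ge1-5\eta,\qquad \mathbb E_{u,v\in Q}\,g(u+v)\ge1-5\eta.$$
For $u\in Q$ we have $R\subseteq2u+\Omega$, so $g_\Omega(2u)\ge g_R(0)|R|/|\Omega|$. Therefore
$$|g_\Omega(2u)-1|\le6\eta\qquad(u\in Q). \tag{9}$$

**Counting.** For $u,v\in Q$ put $\Phi(u,v)=\mathbb E_{w\in\Omega}\,g(2u+w)g(2v-w)$. The triple $(2u+w,\,u+v,\,2v-w)$ is a progression, and each progression arises from at most $|Q|$ choices of $(u,v,w)$. So if
$$\mathbb E_{u,v\in Q}\,g(u+v)\Phi(u,v)\ge1/8,$$
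then $A$ contains at least $\alpha^3|Q||\Omega|/8$ progressions, and (a) holds with $V=Q$. Assume from now on that this average is less than $1/8$.

**Hölder lifting.** In $L^2(\mu_\Omega)$ define $\mathbf a_u(w)=g(2u+w)-1$ and $\mathbf b_v(w)=g(2v-w)-1$. By (9),
$$|\Phi(u,v)-1-\langle\mathbf a_u,\mathbf b_v\rangle|\le12\eta.$$
Consider the measure on $Q^2$ proportional to $g(u+v)$. It is at most $2e^L$ times the uniform measure. Under it, $\Phi$ has mean at most $1/4$, so $\langle\mathbf a_u,\mathbf b_v\rangle$ has mean at most $-0.7$. With the even integer $m=20L$, Jensen's inequality gives
$$\mathbb E_{u,v\in Q}\langle\mathbf a_u,\mathbf b_v\rangle^m\ge\tfrac12e^{-L}(0.7)^m\ge(0.6)^m.$$

**Unbalancing.** Put $k(u,u')=\langle\mathbf a_u,\mathbf a_{u'}\rangle$. Since $\Omega$ is symmetric, this also equals $\langle\mathbf b_u,\mathbf b_{u'}\rangle$. For every $j\ge1$,
$$\mathbb E_{u,u'\in Q}\,k(u,u')^j=\|\mathbb E_u\mathbf a_u^{\otimes j}\|^2=\|\mathbb E_u\mathbf b_u^{\otimes j}\|^2\ge0.$$
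By Cauchy–Schwarz, $\mathbb Ek^m\ge\langle\mathbb E_u\mathbf a_u^{\otimes m},\mathbb E_v\mathbf b_v^{\otimes m}\rangle\ge(0.6)^m$. Put $p=4m=80L$. All terms of the binomial expansion have nonnegative mean, so
$$\mathbb E(1+k)^p\ge\binom{4m}m(0.6)^m\ge(2.4)^m\ge(1.244)^p.$$
By (9), $\mathbb E_{w\in\Omega}\,g(w+2u)g(w+2u')$ differs from $1+k(u,u')$ by at most $12\eta$. Let $\widetilde Q=\{2u:u\in Q\}$. The triangle inequality in $L^p$ gives
$$\mathbb E_{y_1,y_2\in\widetilde Q}\big(\mathbb E_{w\in\Omega}\,g(w+y_1)g(w+y_2)\big)^p\ge(1.24)^p.$$

**Sifting.** Lemma 6 with $s=2$ gives $Y\subseteq\widetilde Q$ with $|Y|\ge e^{-90L^2}|\widetilde Q|$ and $\|g_Y\|_{2,\Omega}\ge1.1$.

Doubling is an automorphism of $G$, so $\widetilde Q$ is a regular Bohr set with the same rank and radius as $Q$. Since $\widetilde Q\subseteq R_\lambda$, (8) gives
$$|\Omega+\widetilde Q+\widetilde Q+\widetilde Q+\widetilde Q|\le2|\Omega|.$$
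Apply Proposition 9 with the Bohr set $\widetilde Q$. Its alternative (i) gives (c). Its alternative (ii) gives (b), because $\ell^3L^2=L^{11/4}$. ∎

## 7. Proofs of the main theorems

*Proof of Theorem 1.* The set $A=\{x:f(x)\ge\delta/2\}$ has density at least $\delta/2$. Choose a sufficiently large integer $L$ with $\log(2/\delta)\le L=O(\mathcal L)$.

Start with $B=G$, regarded as the Bohr set of radius $1$ defined by the trivial character. Apply Proposition 10 repeatedly, replacing $B$ by $V$ whenever (b) or (c) holds.

We always have $e^{-L}\le\alpha(B)\le1$. So (b) occurs $O(L)$ times and (c) occurs at most $L/\ell=L^{3/4}$ times. The process therefore reaches (a). Every rank encountered is at most
$$1+O(L\cdot L^{11/4}\log L)+O(L^{3/4}\cdot L^3\log L)=O(L^{15/4}\log L).$$
Hence each step reduces the radius by a factor at most $L^{O(1)}$, and the final radius is at least $\exp(-O(L\log L))$. The final Bohr set satisfies
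$$|V|\ge\exp\big(-O(L^{19/4}(\log L)^2)\big)|G|.$$
By (a), there are at least $\exp(-O(L^{19/4}(\log L)^2))|G|^2$ pairs $(x,r)$ with $x,x+r,x+2r\in A$. Each has $f(x)f(x+r)f(x+2r)\ge(\delta/2)^3\ge e^{-3L}$. ∎

*Proof of Theorem 2.* Let $A\subseteq\{1,\dots,N\}$ be nonempty, with no nontrivial three-term progression. Its image in $G=\mathbb Z/(2N+1)\mathbb Z$ has none either. Apply Theorem 1 to $f=1_A$ with $\delta=|A|/(2N+1)$.

Only $r=0$ contributes, so the average is at most $1/|G|$. Thus $\log N=O(\mathcal L^{19/4}(\log\mathcal L)^2)$. Since $\mathcal L=O(\log N)$, it follows that
$$\mathcal L\gg(\log N)^{4/19}(\log\log N)^{-8/19}.$$
As $|A|=10(2N+1)e^{-\mathcal L}$, the theorem follows. ∎
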